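\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{corgl}{Corollary}
\newtheorem*{thmnn}{Theorem}
\theoremstyle{definition}
\newtheorem{rems}{Remarks}[section]

\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}
\newcommand{\mb}{\mathbb}
\newcommand{\ot}{\otimes}
\newcommand{\wt}{\widetilde}
\newcommand{\g}{\mf g}
\newcommand{\h}{\mf h}
\newcommand{\gl}{\mf{gl}}
\newcommand{\spl}{\mf{sl}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Mat}{{\rm Mat}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\sgn}{{\rm sgn}}
\newcommand{\rad}{{\rm rad}}
\newcommand{\gr}{{\rm gr}}

\begin{document}

\title[Invariants in the truncated coordinate ring]{Invariants in the truncated coordinate ring of $\gl_n$ in all degrees}
\author{Claude}
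\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider $\g=\gl_n$ in characteristic $p>0$, and let $A_1$ be its coordinate ring modulo the $p$-th powers of the linear functions. Tange found a basis for the invariants in $A_1$ in degrees $\le n$ and conjectured that certain divided power monomials span the $\g$-invariants in every degree. We prove this conjecture for every $n$ and all but finitely many $p$. For these $p$ we determine the dimension of the invariants in each degree. The total dimension is $\frac1{n+1}\binom{p(n+1)}{n}$.

The main step is to show that the isospectral commuting variety of $\gl_n(\mb C)$ is normal and Cohen--Macaulay.

As applications we obtain the dimension of the centre of the restricted enveloping algebra of $\g$, and of the small quantum group of $\spl_n$ at a root of unity of large prime order.
\end{abstract}

\maketitle

\section*{Introduction}
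Fix an algebraically closed field $k$ of characteristic $p>0$, and let $G=\GL_n$ act by conjugation on its Lie algebra $\g$. The truncated coordinate ring $A_1=k[\g]/(x_{ij}^p)$ is isomorphic as a $G$-module to the restricted enveloping algebra $U^{[p]}(\g)$, so $A_1^\g$ is a model for the centre of that algebra. Tange studied $A_1$ as the smallest member $D_1$ of a chain $D_1\subseteq D_2\subseteq\cdots$ of subalgebras of the divided power algebra of $\g^*$. His main result \cite[Thm~2.2]{T} gives three bases for the $G$-invariants of $D_s$ in each degree $r\le n$. For $s=1$ one of them consists of the degree $r$ monomials
\begin{equation}\label{eq.monomials}
e_1^{(m_1)}e_2^{(m_2)}\cdots e_n^{(m_n)},\qquad m_1<p,
\end{equation}
where $e_i(x)=\tr(\wedge^ix)$ and $f^{(m)}$ is the $m$-th divided power of $f$. The top degree of $A_1$ is $(p-1)n^2$, so this leaves most degrees open. Tange conjectured that the restriction maps from the $\gl_{n+1}$-invariants to the $\gl_n$-invariants are surjective. Equivalently, the monomials \eqref{eq.monomials} should span $A_1^\g$ for all $n$, see \cite[Conj~2.1]{T} and the discussion after it. The spanning statement was known for $n\le2$, and had been tested by computer in some cases with $n\le5$.

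We prove it for every $n$ and all $p$ outside a finite set depending on $n$. For these $p$, Theorem~\ref{thm.main} says that $A_1^\g=A_1^G$, that this space is spanned by the monomials \eqref{eq.monomials}, and that its Hilbert series is
\begin{equation}\label{eq.hilbert}
\frac{(1-T^p)\prod_{i=1}^{n-1}(1-T^{p(n+1)-i})}{\prod_{i=1}^n(1-T^i)}\,.
\end{equation}
In particular the monomials are a basis in all degrees $r\le(p-1)(n+1)+1$, and this bound is sharp. The result falls short of the full conjecture: we have no explicit bound for the excluded primes, and for those primes the conjecture remains open. We do not treat the algebras $D_s$ with $s\ge2$.

The closest earlier work in all degrees concerns the small quantum group of $\spl_n$. Lachowska and Qi \cite{LQ1,LQ2} conjectured that the dimension of its centre is a rational Catalan number, and that the principal block contributes $(n+1)^{n-1}$. Bezrukavnikov, Boixeda Alvarez, Shan and Vasserot \cite{BBSV} proved the corresponding lower bounds, using \cite{BL}, and announced analogues of their constructions in characteristic $p$. See also \cite{HKL}. As far as we know, the matching upper bound was open for general $n$. Corollary~\ref{cor.quantum} supplies it when the order of the root of unity is a large prime.

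Our upper bound comes from the isospectral commuting variety $\mf X$ of $\gl_n(\mb C)$, which was introduced by Haiman \cite[Sect~8]{H0}. Ginzburg \cite{G} showed that its normalisation is Gorenstein and that it describes the Hodge filtration on the Harish-Chandra module of Hotta and Kashiwara \cite{HK}. We need that $\mf X$ itself is normal. We deduce this from Haiman's $n!$ theorem for $\binom n2$ and $\binom{n+1}2$ points, with a dimension count in the spirit of \cite{BKR}. Sempliner and Yang \cite{SY} recently proved by other methods that the commuting scheme is normal and Cohen--Macaulay. Their theorem is not used here. Studying invariant differential operators in characteristic $p$ through Azumaya algebras is an idea we take from \cite{BFG}.

Section~\ref{s.prelim} collects the known results that we use and their reductions mod $p$. In Section~\ref{s.iso} we prove that $\mf X$ is normal. In Section~\ref{s.HC} we deduce that the Harish-Chandra system has, up to scalars, at most one solution in a truncated coordinate ring. Section~\ref{s.main} contains the main theorem and its consequences.

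\section{Preliminaries}\label{s.prelim}
We fix $n\ge2$, the case $n=1$ being trivial. Let $\h\subseteq\g$ be the space of diagonal matrices, with coordinates $t_1,\ldots,t_n$. Put $W=S_n$ and $\delta=\prod_{i<j}(t_i-t_j)$. We write $e_a$ and $p_a$ both for the functions $\tr(\wedge^ax)$ and $\tr(x^a)$ on $\g$ and for their restrictions to $\h$.

\subsection{Large primes}
A statement holds \emph{for large $p$} if it holds for all $p$ outside a finite set that depends only on $n$. We always assume $p>n$, and we put $\Lambda=\mb Z_{(p)}$. Subscripts $\mb Z,\Lambda,\mb Q,\mb C$ indicate the base ring.

The $\mb Z$-torsion submodule of a finitely generated module over a noetherian ring is killed by a single nonzero integer. So such a module has no $p$-torsion for large $p$. Likewise, an isomorphism over $\mb Q$ between two such modules is an isomorphism over $\Lambda$ for large $p$.

\subsection{Truncated coordinate rings and divided powers}\label{ss.trunc}
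For a vector space $V$ with coordinates $v_i$ put $A_1(V)=k[V]/(v_i^p)$. This is a module for the Weyl algebra $\mc D(V)$ generated by the $v_i$ and the partial derivatives $\partial_i$. Let $u\mapsto u^\top$ be the anti-automorphism of $\mc D(V)$ with $v_i^\top=v_i$ and $\partial_i^\top=-\partial_i$. Taking the coefficient of $\prod_iv_i^{p-1}$ in a product defines a nondegenerate bilinear form on $A_1(V)$. For this form $u^\top$ is the adjoint of $u$.

Let $D_\Lambda\subseteq\mb Q[\g]$ be the $\Lambda$-span of the monomials $\prod x_{ij}^{m_{ij}}/m_{ij}!$, and put $D=k\ot D_\Lambda$. The ring $D_\Lambda$ is stable under $\mc D(\g_\Lambda)$, and it contains $f^{(m)}=f^m/m!$ for every $f\in\Lambda[\g]$ without constant term. The image $D_1$ of $k[\g]$ in $D$ is isomorphic to $A_1=A_1(\g)$, and we identify the two. By \cite[Cor~1 to Thm~2.2]{T} the monomials \eqref{eq.monomials} lie in $A_1^G$. We put
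$$Z=A_1^\g,\qquad Z_0=\text{the span of the monomials \eqref{eq.monomials}},$$
so that $Z_0\subseteq A_1^G\subseteq Z$.

The next lemma is due to Premet, see \cite[Sect~8]{Pr} and \cite[Rem~2.1.1]{T}. We give a short proof with the antidiagonal initial terms familiar from \cite{Kn}.

\begin{lem}\label{lem.premet}
The kernel of $k[e_1,\ldots,e_n]\to A_1$ is generated by $e_1^p,\ldots,e_n^p$.
\end{lem}
\begin{proof}
Give $x_{ab}$ the weight $(a+b)^2$. A term of $e_i$ is a product of $i$ variables $x_{ab}$ with $\sum(a+b)\ge i(i+1)$. By the Cauchy--Schwarz inequality, the unique term of least weight is $\pm\prod_{a+b=i+1}x_{ab}$. For different $i$ these terms involve disjoint sets of variables. So the terms of least weight of the products $\prod e_i^{m_i}$, all $m_i<p$, are distinct monomials which are nonzero in $A_1$. Hence these products are independent in $A_1$.
\end{proof}

\subsection{Diagonal coinvariants}
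In the polynomial ring in $X_1,\ldots,X_n,Y_1,\ldots,Y_n$ put $p_{ab}=\sum_iX_i^aY_i^b$. Let $R$ be the quotient by the ideal $(p_{ab}\,|\,1\le a+b\le n)$, and let $R^{i,j}$ be its piece of bidegree $(i,j)$. Over $\mb C$ this ideal contains all $W$-invariants without constant term, so it is stable under the derivations
$$E_a=\sum_iX_i^a\frac{\partial}{\partial Y_i},\qquad 1\le a<n.$$

\begin{thmnn}[Haiman {\cite[Sects~3, 4]{H2}}]\
\begin{enumerate}[{\rm(i)}]
\item $R_{\mb C}$ is finite dimensional and, with determinants taken on $\mb C^n$,
\begin{equation}\label{eq.char}
\sum_{i,j}\tr(w,R^{i,j}_{\mb C})\,q^{i-j}=q^{-\binom n2}\,\sgn(w)\,\frac{1-q}{1-q^{n+1}}\cdot\frac{\det(1-q^{n+1}w)}{\det(1-qw)}\,.
\end{equation}
\item The common kernel on $R_{\mb C}$ of the $E_a$ and the multiplications by the $X_i$ is the line spanned by $\delta(X)$.
\end{enumerate}
\end{thmnn}

Part (i) is the specialisation $t=q^{-1}$ of Haiman's character formula, computed in \cite{GH}. Part (ii) is the dual of his operator theorem. That theorem says that the diagonal harmonics are generated from $\delta(X)$ by the $\partial/\partial X_i$ and the $\sum_iY_i(\partial/\partial X_i)^a$, and these are the adjoints of our operators for the apolar form.

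\begin{lem}\label{lem.coinv}
For large $p$ the graded Brauer character of $R=R_k$ is given by \eqref{eq.char}, the $E_a$ act on $R$, and every nonzero ideal of $R$ that is stable under the $E_a$ contains $\delta(X)$.
\end{lem}
\begin{proof}
For large $p$ the module $R_\Lambda$ is free of finite rank, the $E_a$ act on it, and (ii) holds over $k$. The $X_i$ and $E_a$ raise the degree in $X$. So they have a common nonzero null vector in every nonzero stable subspace.
\end{proof}

\subsection{The isospectral Hilbert scheme}
In this subsection we work over $\mb C$. Put $K=\mb C[x,y]$, and let $\mc H_m$ be the Hilbert scheme of ideals of colength $m$ in $K$. Let $\mc X_m\subseteq\mc H_m\times(\mb C^2)^m$ be the reduced variety of pairs $(I,z)$ such that $z=((x_i,y_i))_i$ lists the support of $K/I$ with multiplicities. If $z$ has multiplicities $b_1,\ldots,b_l$, then the fibre of $\mc X_m$ over $z$ has dimension $\sum(b_i-1)$, see \cite{Br}. The map $\mc X_m\to(\mb C^2)^m$ is an isomorphism over the tuples of distinct points.

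Let $\mc P_m$ be the direct image on $\mc H_m$ of the structure sheaf of $\mc X_m$, and let $P(I)$ be its fibre at $I$. This is a quotient algebra of $\mb C[x_1,y_1,\ldots,x_m,y_m]$.

\begin{thmnn}[Haiman {\cite[Sect~3, in particular Prop~3.7.3]{H1}}]
The variety $\mc X_m$ is Cohen--Macaulay of dimension $2m$. The sheaf $\mc P_m$ is a vector bundle whose fibres afford the regular representation of $S_m$. If $I$ is a monomial ideal, then the socle of the local ring $P(I)$ is its sign component.
\end{thmnn}

\begin{lem}\label{lem.fibre}
Let $I\in\mc H_m$.
\begin{enumerate}[{\rm(i)}]
\item Every nonzero $S_m$-stable ideal of $P(I)$ contains the line $P(I)^\sgn$.
\item For $f\in K$ we have $f(x_1,y_1)=0$ in $P(I)$ if and only if $f\in I$.
\end{enumerate}
\end{lem}
\begin{proof}
(i). Multiplication followed by projection is a pairing $\mc P_m\ot\mc P_m\to\mc P_m^\sgn$. The locus where it is degenerate is closed, is stable under the torus $(\mb C^\times)^2$, and contains no monomial ideal. So it is empty. Hence a nonzero ideal of $P(I)$ has an element with nonzero sign component, and a stable ideal contains that component.\\
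(ii). Since $\mc X_m$ is reduced, $(I,z)\mapsto(I,(x_1,y_1))$ maps it to the universal subscheme. So $f\mapsto f(x_1,y_1)$ defines a map $K/I\to P(I)^{S_{m-1}}$. The $S_{m-1}$-invariant polynomials are generated by $x_1$, $y_1$ and the $S_m$-invariants, and the latter are scalars in $P(I)$. So this map is surjective. Both sides have dimension $m$.
\end{proof}

\subsection{Invariant differential operators}
Let $\tau(\g)\subseteq\mc D(\g)$ be the vector fields of the conjugation action. Using the trace form, $p_a$ also defines constant coefficient operators $p_a(\partial_x)$ on $\g$ and $p_a(\partial_t)$ on $\h$. Over any base ring put $B=\mc D(\h)^W$.

\begin{thmnn}[Harish-Chandra \cite{HC}, Wallach \cite{W}, Levasseur--Stafford \cite{LS1,LS2}]
There is a surjective algebra homomorphism $\rad:\mc D(\g_{\mb Q})^G\to B_{\mb Q}$ with
\begin{equation}\label{eq.rad}
\rad(u)(\delta\cdot f|_\h)=\delta\cdot(uf)|_\h\qquad\text{for all }f\in\mb Q[\g]^G.
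\end{equation}
Its kernel is $(\mc D(\g_{\mb Q})\tau(\g_{\mb Q}))^G$. It sends $p_a(x)$ to $p_a(t)$ and $p_a(\partial_x)$ to $p_a(\partial_t)$. For $1\le a\le n$ these $2n$ images generate $B_{\mb Q}$.
\end{thmnn}

Call $u\in\mc D(\g_\Lambda)$ \emph{invariant} if it lies in $\mc D(\g_{\mb Q})^G$. Put $H=\mc D(\h)\rtimes W$ and $\epsilon=\frac1{n!}\sum_{w\in W}w$.

\begin{lem}\label{lem.spread}
For large $p$ the following hold.
\begin{enumerate}[{\rm(i)}]
\item $B_\Lambda$ is generated by the $p_a(t)$ and $p_a(\partial_t)$, $1\le a\le n$.
\item If $u\in\mc D(\g_\Lambda)$ is invariant and $\rad(u)=0$, then $u\in\mc D(\g_\Lambda)\tau(\g_\Lambda)$.
\item $H\epsilon H=H$ over $k$.
\item For $a\le n$, the action of $p_a(\partial_x)$ on $\mb Q[\g]^G=\mb Q[e_1,\ldots,e_n]$ is given by a polynomial over $\Lambda$ in the $e_i$ and the $\partial/\partial e_i$.
\end{enumerate}
\end{lem}
\begin{proof}
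Over $\mb Z[1/n!]$ the algebra $B$ is finitely generated, since its associated graded algebra is. So (i) follows by clearing finitely many denominators. The same argument gives (iv), and also (iii), because $H_{\mb Q}$ is simple. For (ii), note that $\mc D(\g_{\mb Z})/\mc D(\g_{\mb Z})\tau(\g_{\mb Z})$ has no $p$-torsion for large $p$.
\end{proof}

\section{The isospectral commuting variety}\label{s.iso}
In this section the ground field is $\mb C$. Let $\mf C$ be the reduced variety of pairs $(\xi,\eta)$ of commuting $n\times n$ matrices. It is irreducible of dimension $n^2+n$ by \cite{MT}. The \emph{isospectral commuting variety} $\mf X\subseteq\mf C\times(\mb C^2)^n$ is the reduced variety of triples $(\xi,\eta,z)$ such that $z$ lists the joint eigenvalues of $\xi$ and $\eta$ with multiplicities. Put
$$N=\binom n2,\qquad M=N+n=\binom{n+1}2,$$
so that $\dim\mf C=2M$.

\subsection{A chart in the nested Hilbert scheme}
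Let $K_{<c}\subseteq K$ be the polynomials of degree $<c$, and let $\mc U_c$ be the open set of ideals $I$ with $K=I\oplus K_{<c}$. For $I\in\mc U_c$, each monomial of degree $c$ is the leading form of a unique element of $I$. These $c+1$ elements generate $I$, and their coefficients embed $\mc U_c$ in an affine space. We have $\mc U_{n-1}\subseteq\mc H_N$ and $\mc U_n\subseteq\mc H_M$. Let $\mc N\subseteq\mc U_{n-1}\times\mc U_n$ be the reduced variety of pairs $(I,J)$ with $J\subseteq I$.

\begin{lem}\label{lem.chart}
There is an isomorphism $\mc N\cong\mf C$ which sends $(I,J)$ to the matrices of $x$ and $y$ on $I/J$ in a suitable basis.
\end{lem}
\begin{proof}
Let $(I,J)\in\mc N$, and let $f_i\in I$ have leading form $x^{n-i}y^{i-1}$, $1\le i\le n$. The $f_i$ are a basis of $I\cap K_{<n}$, so their classes are a basis of $I/J$. Taking the matrices $\xi,\eta$ of $x,y$ in this basis defines a morphism $\mc N\to\mf C$.

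Conversely, let $(\xi,\eta)\in\mf C$, and let $\varepsilon_1,\ldots,\varepsilon_n$ be the standard basis of $\mb C^n$. Let $\Phi$ be the $n\times(n-1)$ matrix over $K$ with columns
$$(y-\eta)\varepsilon_j-(x-\xi)\varepsilon_{j+1},\qquad 1\le j<n.$$
Let $g=(g_1,\ldots,g_n)$ be its maximal minors, with signs chosen such that $g\Phi=0$ and $g_i$ has leading form $x^{n-i}y^{i-1}$. The complex
$$0\to K^{n-1}\stackrel{\Phi}{\to}K^n\stackrel{g}{\to}K$$
is filtered by degree, and its associated graded complex is the Hilbert--Burch resolution of $K/(x,y)^{n-1}$. So it is exact, and $I=(g_1,\ldots,g_n)$ lies in $\mc U_{n-1}$.

Make $\mb C^n$ a $K$-module through $\xi$ and $\eta$. The $K$-linear map $K^n\to\mb C^n$ which fixes the $\varepsilon_i$ kills the columns of $\Phi$. So it induces a surjection $I\to\mb C^n$, $g_i\mapsto\varepsilon_i$. Its kernel $J$ satisfies $K=J\oplus K_{<n}$. It contains the elements $xg_i-\sum_l\xi_{li}g_l$ and $yg_i-\sum_l\eta_{li}g_l$, whose leading forms include all monomials of degree $n$. Thus $(I,J)\in\mc N$ depends polynomially on $(\xi,\eta)$, and the first morphism takes it back to $(\xi,\eta)$.

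Finally, start with $(I,J)\in\mc N$ and form $\xi,\eta,\Phi,g$. The element $yf_j-xf_{j+1}$ lies in $I\cap K_{<n}$, so it is a linear combination of the $f_i$. Reducing mod $J$ shows that the vector of coefficients is $\eta\varepsilon_j-\xi\varepsilon_{j+1}$. This means that $(f_1,\ldots,f_n)\Phi=0$. Now $\Phi$ has rank $n-1$, and neither the $f_i$ nor the $g_i$ have a common factor. Comparing leading forms gives $f_i=g_i$. So we recover $I$, and then also $J$.
\end{proof}

\subsection{Normality}
\begin{thm}\label{thm.normal}
The variety $\mf X$ is normal and Cohen--Macaulay.
\end{thm}
\begin{proof}
Form the scheme-theoretic fibre product
$$\mc Z=\mc X_N\times_{(\mb C^2)^N}\mc X_M,$$
where $\mc X_M$ is mapped to $(\mb C^2)^N$ by its first $N$ points.

\emph{Step 1: $\mc Z$ is Cohen--Macaulay of pure dimension $2M$.}
Stratify $(\mb C^2)^M$ according to which points coincide. Consider a stratum with $l$ distinct points, the $i$-th of which occurs $b_i$ times in all and $a_i$ times among the first $N$. The part of $\mc Z$ over it has dimension
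$$\sum_{i=1}^l\big(2+(b_i-1)+\max(a_i-1,0)\big)\le\sum_{i=1}^l2b_i=2M.$$
But $\mc Z$ is defined by $2N$ equations in the Cohen--Macaulay variety $\mc X_N\times\mc X_M$ of dimension $2N+2M$. So these equations form a regular sequence along $\mc Z$.

\emph{Step 2: the sign component.}
Let $\phi:\mc Z\to\mc T=\mc H_N\times\mc H_M\times(\mb C^2)^n$ be the map which forgets the first $N$ points. It is finite, and it is invariant under the group $S_N$ which permutes these points. Put $\mc K=(\phi_*\mc O_{\mc Z})^\sgn$. As a direct summand of $\phi_*\mc O_{\mc Z}$, this sheaf has depth $2M$ at each closed point of its support, and the support has dimension $\le2M$.

The scheme $\mc Z$ is closed in $\mc X_N\times\mc H_M\times(\mb C^2)^n$. So $\phi_*\mc O_{\mc Z}$ is an $S_N$-equivariant quotient of the pull-back of $\mc P_N$ to $\mc T$. Hence $\mc K$ is a quotient of the pull-back of the \emph{line bundle} $\mc P_N^\sgn$. It follows that $\mc K$ is locally isomorphic to $\mc O_{\mc Y}$, where $\mc Y\subseteq\mc T$ is the closed subscheme defined by its annihilator. So $\mc Y$ is Cohen--Macaulay of pure dimension $2M$.

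Let $(I,J,z)$ be a closed point of $\mc Y$. The fibre of $\phi_*\mc O_{\mc Z}$ at this point is $P(I)/\mf a$ for an $S_N$-stable ideal $\mf a$, and it has a nonzero sign component. So $\mf a=0$ by Lemma~\ref{lem.fibre}(i). The fibre is also an algebra over $P(J)$, so $f(x_1,y_1)$ vanishes in it for all $f\in J$. By Lemma~\ref{lem.fibre}(ii) we get $J\subseteq I$. Since the point lies in $\phi(\mc Z)$, the tuple $z$ lists the support of $I/J$ with multiplicities.

\emph{Step 3: $\mf X$ is open in $\mc Y$.}
Let $\mc Y^\circ$ be the open part of $\mc Y$ where $J$ is radical. There $\mc Z$ is the variety of $M$-tuples of distinct points, on which $S_N$ acts freely, and $\mc K$ is the direct image of a line bundle on the quotient. So $\mc Y^\circ$ is reduced and irreducible. It dominates both $\mc H_N$ and $\mc H_M$, so it meets the open part $\mc Y'$ of $\mc Y$ over $\mc U_{n-1}\times\mc U_n$.

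By Step~2 and Lemma~\ref{lem.chart}, the underlying set of $\mc Y'$ is a closed subset of $\mf X$. Every irreducible component of $\mc Y'$ is therefore finite over $\mc N\cong\mf C$. It has dimension $2M$, so it maps onto $\mc N$, and hence it meets $\mc Y^\circ$. Thus $\mc Y'$ is irreducible and generically reduced. Being Cohen--Macaulay, it is reduced. Finally, $\mc Y'$ is stable under $S_n$, which is transitive on the fibres of $\mf X\to\mf C$. So $\mc Y'=\mf X$, and $\mf X$ is Cohen--Macaulay.

\emph{Step 4: $\mf X$ is smooth in codimension one.}
If $\xi$ is regular, then $\eta=f(\xi)$ for a unique polynomial $f$ of degree $<n$, and $y_i=f(x_i)$. So this open part of $\mf X$ is isomorphic to $(\g_{\rm reg}\times_{\h/W}\h)\times\mb C^n$. It is smooth because $\g_{\rm reg}\to\h/W$ is smooth. The same holds where $\eta$ is regular.

The pairs in $\mf C$ for which $\xi$ has a given Jordan type with $l$ distinct eigenvalues form an irreducible set of dimension $n^2+l$. If $\xi$ is not regular and $l\ge n-1$, then $\xi$ is diagonalisable with one double eigenvalue, and the general $\eta$ commuting with it is regular. So the locus where neither matrix is regular has codimension $\ge2$. By Serre's criterion $\mf X$ is normal.
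\end{proof}

\begin{rems}
1.\ Together with \cite[Thm~1.3.4]{G}, the theorem shows that $\mf X$ is Gorenstein.\\
2.\ It also shows that the reduced variety $\mf C=\mf X/W$ is normal and Cohen--Macaulay. This is a special case of the main theorem of \cite{SY}.\\
3.\ The theorem does not extend to all reductive Lie algebras: it fails for $\mf{sp}_6$ by an example of Haiman, see \cite[Sect~1]{G}.
\end{rems}

\section{The Harish-Chandra system}\label{s.HC}
Put $V=\g\times\h$ and $d=n^2$. The \emph{Harish-Chandra system} consists of the operators
\begin{equation}\label{eq.HC}
\tau(\g),\qquad p_a(x)-p_a(t),\qquad p_a(\partial_x)-p_a(-\partial_t)\qquad(1\le a\le n).
\end{equation}
Let $\mc M$ be the quotient of $\mc D(V)$ by the left ideal that they generate. Let $\wt\g$ be the variety of pairs consisting of a matrix and a complete flag which it stabilises. Let $\pi:\wt\g\to V$ record the matrix and its eigenvalues in the order given by the flag. The scheme $\wt\g$ is smooth over $\mb Z$ of relative dimension $d$, and $\pi$ is projective.

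\begin{thmnn}[Hotta--Kashiwara {\cite[Sect~4]{HK}}, Ginzburg {\cite[Thm~1.3.3]{G}}]
Over $\mb C$ the module $\mc M$ is simple and is isomorphic to the $\mc D$-module direct image $\pi_+\mc O_{\wt\g}$. For the resulting Hodge filtration, $\gr\,\mc M$ is isomorphic to the coordinate ring of the normalisation of $\mf X$, as a module over $\mb C[T^*V]\cong\mb C[\g^2\times\h^2]$.
\end{thmnn}

\subsection{Hodge cohomology}
\begin{lem}\label{lem.hodge}
The following hold over $\mb C$, and over $k$ for large $p$.
\begin{enumerate}[{\rm(i)}]
\item $H^i(\wt\g,\Omega^j)=0$ for $i+j>d$.
\item The fibre at $0\in V$ of the module $\bigoplus_{i+j=d}H^i(\wt\g,\Omega^j)$ has dimension $\le1$.
\end{enumerate}
\end{lem}
\begin{proof}
By Saito's theorem on projective direct images \cite[2.3.7, Thm~5.3.1]{Sa}, the graded de Rham complex of $\mc M_{\mb C}$ is isomorphic in the derived category to $\bigoplus_jR\pi_*\Omega^j[d-j]$. The former is the Koszul complex which computes $\gr\,\mc M\ot^L_{\mb C[T^*V]}\mb C[V]$. It lies in degrees $\le0$, which gives (i). In degree $0$ we get
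$$\bigoplus_{i+j=d}H^i(\wt\g,\Omega^j)\cong\gr\,\mc M\ot_{\mb C[T^*V]}\mb C[V].$$
By Theorem~\ref{thm.normal} we have $\gr\,\mc M\cong\mb C[\mf X]$, which is a cyclic module. This gives (ii).

The $\mb Z[V]$-modules $H^i(\wt\g_{\mb Z},\Omega^j)$ are finitely generated. For large $p$ neither they nor their fibres at $0$ have $p$-torsion. Then their formation commutes with base change to $k$, and (i) and (ii) follow over $k$.
\end{proof}

\subsection{Solutions in the truncated coordinate ring}
\begin{prop}\label{prop.solutions}
For large $p$, the common kernel of the operators \eqref{eq.HC} on $A_1(V)$ has dimension $\le1$.
\end{prop}
\begin{proof}
Let $\mc M^\top$ be $\mc M$ regarded as a right module through $\top$. By the bilinear form of Section~\ref{ss.trunc}, the common kernel is dual to $\mc M^\top\ot_{\mc D(V)}A_1(V)$. This space is the fibre at $0$ of the $k[V]^p$-module $\mc M^\top\ot_{\mc D(V)}k[V]$. We will identify that module with a de Rham cohomology group.

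Choose a finite affine cover of $\wt\g_{\mb Z}$, and let $C_{\mb Z}$ be the total \v Cech complex of the de Rham complex $\Omega^\bullet_{\wt\g}\ot\pi^*\mc D_V$. It is a bounded complex of right $\mc D(V_{\mb Z})$-modules. Its cohomology is finitely generated, since it is the abutment of a spectral sequence with terms $H^i(\wt\g_{\mb Z},\Omega^j)\ot_{\mb Z[V]}\mc D(V_{\mb Z})$. Over $\mb C$ the complex $C[d]$ computes the direct image. So $H^d(C_{\mb C})\cong\mc M^\top_{\mb C}$, and $H^i(C_{\mb C})=0$ for $i>d$.

Homomorphisms between finitely presented modules commute with field extension, so there is a nonzero map $\mc M^\top_{\mb Q}\to H^d(C_{\mb Q})$. Both modules are simple, so it is an isomorphism. Hence, for large $p$,
$$H^d(C_\Lambda)\cong\mc M^\top_\Lambda\qquad\text{and}\qquad H^i(C_\Lambda)=0\quad\text{for }i>d.$$

Each term of $C_\Lambda$ has the form $F\ot_{\Lambda[V]}\mc D(V_\Lambda)$ with $F$ flat over $\Lambda$. So it is acyclic for the functor $-\ot_{\mc D(V_\Lambda)}k[V]$. This functor turns $C_\Lambda$ into the \v Cech--de Rham complex of $\wt\g_k$. Since the functor is right exact and $H^d$ is the top cohomology, we obtain an isomorphism of $k[V]^p$-modules
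$$\mc M^\top\ot_{\mc D(V)}k[V]\cong H^d_{\rm dR}(\wt\g_k).$$

The Cartier isomorphism \cite[Thm~7.2]{Ka} gives the conjugate spectral sequence
$$E_2^{i,j}=H^i(\wt\g_k^{(1)},\Omega^j)\Longrightarrow H^{i+j}_{\rm dR}(\wt\g_k),$$
where $(1)$ denotes the Frobenius twist. It is linear over $k[V^{(1)}]=k[V]^p$. By Lemma~\ref{lem.hodge}(i), all differentials leaving total degree $d$ vanish. So $H^d_{\rm dR}(\wt\g_k)$ has a filtration whose factors are quotients of the $E_2^{i,d-i}$. By Lemma~\ref{lem.hodge}(ii) its fibre at $0$ has dimension $\le1$.
\end{proof}

\section{The algebra $A_1$}\label{s.main}
From now on the ground field is $k$, and $p$ is so large that the conclusions of Lemmas~\ref{lem.coinv} and~\ref{lem.spread} and of Proposition~\ref{prop.solutions} hold.

\subsection{Operators on the invariants}
An invariant $u\in\mc D(\g_\Lambda)$ commutes with $\tau(\g)$, so it acts on $Z=A_1^\g$. By Lemma~\ref{lem.spread}(ii) it acts as zero if $\rad(u)=0$. By Lemma~\ref{lem.spread}(i) every element of $B_\Lambda$ is $\rad(u)$ for some invariant $u\in\mc D(\g_\Lambda)$. So $Z$ is a module for $B=k\ot B_\Lambda$. It is a graded module if we put $\deg t_i=1$ and $\deg\partial_i=-1$.

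By Lemma~\ref{lem.spread}(iii), taking $W$-invariants is an equivalence from $H$-modules to modules over $\epsilon H\epsilon\cong B$. Its quasi-inverse is both its left and its right adjoint, so it is given by
$$U\mapsto\wt U=\mc D(\h)\ot_BU\cong\Hom_B(\mc D(\h),U).$$

The centre of $\mc D(\h)$ is the polynomial ring $k[X,Y]$ in the $X_i=t_i^p$ and $Y_i=\partial_i^p$, and $\mc D(\h)$ is an Azumaya algebra of rank $p^{2n}$ over it \cite{Re}. Its fibre at $X=Y=0$ is the endomorphism algebra of $L=A_1(\h)$. We regard $L$ as a graded $H$-module in the obvious way.

\begin{lem}\label{lem.stable}
The space $Z_0$ is a $B$-submodule of $Z$. It is stable under multiplication by $e_a^{(p)}$ for $2\le a\le n$.
\end{lem}
\begin{proof}
Let $\Gamma\subseteq D_\Lambda$ be the $\Lambda$-span of all products $e_1^{m_1}e_2^{(m_2)}\cdots e_n^{(m_n)}$. Since $e_1^p=0$ in $D$, the image of $\Gamma$ in $D$ spans $Z_0$. The lattice $\Gamma$ is stable under the $e_i$, the $\partial/\partial e_i$, and the $e_a^{(p)}$ with $a\ge2$. Now apply Lemma~\ref{lem.spread}(i) and (iv).
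\end{proof}

\begin{lem}\label{lem.sub}
The subspace $\delta(X)\wt Z_0$ of $\wt Z_0$ contains a graded $H$-submodule isomorphic to $L$, with its grading raised by $(p-1)\binom n2$.
\end{lem}
\begin{proof}
Consider the $H$-module $Q=k[\h]/(e_1^p,\ldots,e_n^p)\ot\sgn$, graded such that $\delta$ has degree $0$. We have
$$Q^W=\delta\cdot k[e_1,\ldots,e_n]/(e_1^p,\ldots,e_n^p).$$
The map $Q^W\to Z_0$, $\delta f\mapsto f$, is injective by Lemma~\ref{lem.premet}. It is $B$-linear by \eqref{eq.rad} and Lemma~\ref{lem.spread}(i). So $Q$ embeds in $\wt Z_0$.

We have $e_j^p=e_j(X)$, and $k[\h]$ is free over $k[X]$. The socle of the ring $k[X]/(e_1(X),\ldots,e_n(X))$ is spanned by $\delta(X)$. So $\delta(X)Q\cong L$ as $\mc D(\h)$-modules. The group $W$ acts on $\delta(X)$ by the sign character, which cancels the twist in $Q$. The lowest degree of $\delta(X)Q$ is $p\binom n2-\binom n2$.
\end{proof}

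The next proof uses the standard derivations obtained by dividing a commutator by $p$, see for example \cite{BK}. They turn multiplication by the $e_a^{(p)}$ into the operators $E_{a-1}$.

\begin{lem}\label{lem.ann}
The annihilators in $k[X,Y]$ of $\wt Z$ and of $\wt Z_0$ are both equal to $(p_{ab}\,|\,1\le a+b\le n)$. So $\wt Z$ and $\wt Z_0$ are faithful $R$-modules.
\end{lem}
\begin{proof}
Let $U$ be $Z$ or $Z_0$, and let $\mf a$ be the annihilator of $\wt U$ in $k[X,Y]$. The central elements $e_j(X)=e_j(t)^p$ and $p_{0j}=p_j(\partial_t)^p$ lie in $B$. They act on $U$ as $e_j(x)^p$ and $p_j(\partial_x)^p$, and these operators kill $A_1$. So $e_j(X)$ and $p_{0j}$ lie in $\mf a$ for $1\le j\le n$.

Let $2\le a\le n$. Since $e_a^p$ is central mod $p$, the formula
$$\theta_a(v)=\frac1{p!}[e_a^p,v]$$
defines a derivation of $\mc D(\h_\Lambda)$ which preserves $B_\Lambda$. We use the same symbol for the induced derivation of $\mc D(\h)$. Let $b\in B_\Lambda$, and write $b=\rad(u)$ with $u\in\mc D(\g_\Lambda)$ invariant. Then $u'=\frac1{p!}[e_a^p,u]$ is an invariant element of $\mc D(\g_\Lambda)$ with $\rad(u')=\theta_a(b)$. As operators on $D_\Lambda$ we have $u'=[e_a^{(p)},u]$. Therefore
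$$e_a^{(p)}(bz)=\theta_a(b)z+b(e_a^{(p)}z)\qquad\text{for }b\in B,\ z\in U.$$
The space $U$ is stable under $e_a^{(p)}$, by Lemma~\ref{lem.stable} or because $Z$ is an algebra containing this element. So
$$\Theta_a(v\ot z)=\theta_a(v)\ot z+v\ot e_a^{(p)}z$$
is a well-defined operator on $\wt U=\mc D(\h)\ot_BU$. It satisfies $[\Theta_a,v]=\theta_a(v)$ for $v\in\mc D(\h)$. A derivation preserves the centre, so $\mf a$ is stable under $\theta_a$.

We now compute $\theta_a$ on the centre. Clearly $\theta_a(X_i)=0$. For $f\in\Lambda[\h]$ we have
$$[\partial_i^p,f^p]=\sum_{j=1}^p\binom pj\,\partial_i^j(f^p)\,\partial_i^{p-j}.$$
The terms with $j<p$ are divisible by $p^2$. The polynomial $\partial_i^p(f^p)/p!$ is the coefficient of $s^p$ in $f(t_1,\ldots,t_i+s,\ldots,t_n)^p$, so it is congruent to $(\partial_if)^p$ mod $p$. Hence $\theta_a(Y_i)=-(\partial_ie_a)(X)$. Now $\partial_ie_a=\sum_{j<a}(-t_i)^je_{a-1-j}$. So, modulo the ideal generated by $e_1(X),\ldots,e_n(X)$, the derivation $\theta_a$ agrees with $\pm E_{a-1}$ on $k[X,Y]$.

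It follows that $\mf a$ is stable under $E_1,\ldots,E_{n-1}$. For $1\le a+b\le n$ we have $E_1^a(p_{0,a+b})=\frac{(a+b)!}{b!}p_{ab}$, so $p_{ab}\in\mf a$. The image of $\mf a$ in $R$ is an ideal which is stable under the $E_a$. By Lemma~\ref{lem.sub} it does not contain $\delta(X)$. So it is zero by Lemma~\ref{lem.coinv}.
\end{proof}

\begin{lem}\label{lem.socle}
$\dim\Hom_{\mc D(\h)}(L,\wt Z)\le1$.
\end{lem}
\begin{proof}
Since $\wt Z\cong\Hom_B(\mc D(\h),Z)$, this space is $\Hom_B(L,Z)$. The bilinear form on $L$ identifies $\Hom_k(L,A_1)$ with $A_1\ot L=A_1(V)$. Under this identification, precomposition with $v\in\mc D(\h)$ becomes the action of $v^\top$. A $B$-linear map $L\to Z$ has its image killed by $\tau(\g)$. It intertwines $p_a(t)$ with $p_a(x)$, and $p_a(\partial_t)$ with $p_a(\partial_x)$. So it is killed by the operators \eqref{eq.HC}, and Proposition~\ref{prop.solutions} applies.
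\end{proof}

\subsection{Group invariants and infinitesimal invariants}
\begin{thm}\label{thm.main}
For every $n$ there is a number $p_0(n)$ such that the following hold for $p\ge p_0(n)$.
\begin{enumerate}[{\rm(i)}]
\item $A_1^\g=A_1^G$, and this space is spanned by the monomials $\prod_{i=1}^ne_i^{(m_i)}$ with $m_1<p$.
\item Its Hilbert series is \eqref{eq.hilbert}, and its dimension is $\frac1{n+1}\binom{p(n+1)}{n}$.
\end{enumerate}
\end{thm}
\begin{proof}
(i). The ring $R$ is artinian and local with algebraically closed residue field. So the Azumaya algebra $\mc D(\h)\ot_{k[X,Y]}R$ is isomorphic to $\Mat_{p^n}(R)$, and its only simple module is $L$. By Lemma~\ref{lem.ann}, the modules $\wt Z_0\subseteq\wt Z$ correspond under Morita equivalence to faithful $R$-modules $Z_0'\subseteq Z'$.

By Lemma~\ref{lem.socle} the socle of $Z'$ is simple. So $Z'$ embeds in the injective hull $R^*=\Hom_k(R,k)$ of $k$. Every submodule of $R^*$ has the form $(R/\mf a)^*$, where $\mf a$ is its annihilator. As $Z_0'$ is faithful, we get $Z_0'=Z'=R^*$. Hence $\wt Z_0=\wt Z$. Taking $W$-invariants gives $Z_0=Z$.

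\noindent
(ii). Let $\mf m$ be the maximal ideal of $R$, and let $F_j\subseteq\wt Z$ be the subspace killed by $\mf m^j$. Then $F_1$ is the socle of $\wt Z$ as a $\mc D(\h)$-module. By Lemmas~\ref{lem.sub} and~\ref{lem.socle} it is $L$ with its grading raised by $(p-1)\binom n2$. Multiplication gives graded $W$-equivariant injections
$$F_{j+1}/F_j\to\Hom_k(\mf m^j/\mf m^{j+1},F_1).$$
They are bijective, because $\dim\wt Z=p^n\dim R$ by the proof of (i). So $\wt Z$ has the same graded Brauer character as $R^*\ot F_1$.

We have $\deg X_i=p$ and $\deg Y_i=-p$. By the symmetry between $X$ and $Y$, the character of $R^*$ is therefore \eqref{eq.char} with $q=T^p$. The character of $L$ is $\det(1-T^pw)/\det(1-Tw)$. Put $c=p(n+1)$. Multiplying and averaging over $W$, we find that the Hilbert series of $Z=\wt Z^W$ is
$$T^{-\binom n2}\,\frac{1-T^p}{1-T^c}\cdot\frac1{n!}\sum_{w\in W}\sgn(w)\frac{\det(1-T^cw)}{\det(1-Tw)}\,.$$
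The average is the elementary symmetric function
$$e_n(1,T,\ldots,T^{c-1})=T^{\binom n2}\prod_{i=1}^n\frac{1-T^{c-i+1}}{1-T^i}\,.$$
This gives \eqref{eq.hilbert}. Its value at $T=1$ is $\frac pc\binom cn$.
\end{proof}

\begin{corgl}\label{cor.basis}
Let $n\ge2$ and $p\ge p_0(n)$. The monomials \eqref{eq.monomials} of degree $r$ form a basis of the degree $r$ part of $A_1^\g$ for all $r\le(p-1)(n+1)+1$. In the next degree they satisfy exactly one linear relation, up to scalars.
\end{corgl}
\begin{proof}
The monomials are counted by $(1-T^p)/\prod_{i=1}^n(1-T^i)$. The remaining factor in \eqref{eq.hilbert} is $1-T^{(p-1)(n+1)+2}$ plus terms of higher degree.
\end{proof}

\subsection{The restriction property}
For $n'>n$ we embed $\gl_n$ in $\gl_{n'}$ as the upper left block. The three families in \cite[Thm~2.2]{T} for $s=1$ are the divided $e_\lambda$ with fewer than $p$ parts equal to $1$, the divided $h_\lambda$ with the same condition, and the sums of the divided $p_\lambda$ over the $1$-equivalence classes of partitions.

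\begin{corgl}\label{cor.restriction}
Let $p\ge p_0(n)$. Then the restriction map $A_1(\gl_{n'})^{\GL_{n'}}\to A_1(\gl_n)^{\gl_n}$ is surjective for all $n'>n$. Each of the three families spans $A_1(\gl_n)^{\gl_n}$ in every degree.
\end{corgl}
\begin{proof}
Each monomial \eqref{eq.monomials} is the restriction of the same monomial for $\gl_{n'}$, which is $\GL_{n'}$-invariant. So the first assertion follows from Theorem~\ref{thm.main}(i). Given a degree $r$, choose $n'\ge r$. By \cite[Thm~2.2]{T} each family is then a basis of the $\GL_{n'}$-invariants of degree $r$, and it restricts to the same family for $\gl_n$.
\end{proof}

\subsection{Dimensions of centres}
\begin{corgl}\label{cor.centre}
Let $p\ge p_0(n)$. Then $G$ acts trivially on the centre of $U^{[p]}(\g)$, and this centre has dimension $\frac1{n+1}\binom{p(n+1)}n$. Its $r$-th filtration subspace has dimension equal to the sum of the coefficients of $1,T,\ldots,T^r$ in \eqref{eq.hilbert}.
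\end{corgl}
\begin{proof}
The centre is $U^{[p]}(\g)^\g$, and $U^{[p]}(\g)\cong A_1$ as filtered $G$-modules, see \cite[Rem~1.2.3]{T}.
\end{proof}

\begin{corgl}\label{cor.quantum}
Let $p\ge p_0(n)$ be a prime with $p>n\ge2$, let $\zeta\in\mb C$ be a primitive $p$-th root of unity, and let $\mf u_\zeta$ be the small quantum group of $\spl_n$, of dimension $p^{n^2-1}$. Then ${\rm SL}_n(\mb C)$ acts trivially on the centre of $\mf u_\zeta$, and this centre has dimension
$$\frac1{p(n+1)}\binom{p(n+1)}n.$$
The centre of the principal block has dimension $(n+1)^{n-1}$.
\end{corgl}
\begin{proof}
By \cite[Sect~6]{Lu}, $\mf u_\zeta$ has a free $\mb Z[\zeta]$-form whose reduction modulo $1-\zeta$ is $U^{[p]}(\spl_n)$. The dimension of the centre cannot drop under reduction. Since $p\nmid n$, we have $U^{[p]}(\g)\cong U^{[p]}(\spl_n)\ot k^p$. So by Corollary~\ref{cor.centre} the displayed number is an upper bound.

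By \cite[Thms~A--C and Sect~1.2]{BBSV}, the ${\rm SL}_n(\mb C)$-invariant part of the centre contains a subspace of exactly this dimension. That subspace is compatible with the block decomposition, and its principal block component has dimension $(n+1)^{n-1}$. It must therefore be the whole centre.
\end{proof}

\begin{rems}
1.\ The number $p_0(n)$ comes from reducing mod $p$ finitely many statements proved in characteristic $0$. These are the statements in Lemmas~\ref{lem.coinv}, \ref{lem.spread} and~\ref{lem.hodge}, and the isomorphism of Hotta and Kashiwara. The argument gives no estimate for $p_0(n)$. It averages over $W$, so it does not apply when $p\le n$.\\
2.\ For $n=2$, formula \eqref{eq.hilbert} gives the total dimension $(3p^2-p)/2$. This agrees with \cite[Rem~2.2.4]{T}, where it is obtained for all $p$.\\
3.\ It is natural to ask whether \eqref{eq.hilbert}, with $p$ replaced by $p^s$, is the Hilbert series of $D_s^G$ for all $s$. This agrees with the computations for $n=2$ in \cite[Sect~2.4]{T}. For $s\to\infty$ it gives the dimensions suggested for the centres of the Schur algebras in \cite[Rem~1.2.4]{T}. We have no proof for $s\ge2$.
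\end{rems}

\end{document}
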